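\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[framemethod=tikz]{mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newenvironment{gbox}{\begin{mdframed}[backgroundcolor=gray!25]}{\end{mdframed}}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Deterministic Expander Decomposition in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $(\eps,\phi)$-expander decomposition splits an $m$-edge graph into parts of conductance at least $\phi$ by cutting at most $\eps m$ edges. Randomized algorithms find one in near-linear time, while the best deterministic bound for general graphs is $m^{1+o(1)}$. Chuzhoy et al.\ \cite{CGLNPS20} asked whether $\Ot(m)$ time is possible deterministically, even at a subpolynomial loss in quality.

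We show that it is. We give a deterministic algorithm that computes an $(\eps,\eps/m^{o(1)})$-expander decomposition of any graph in $O(m\log^* m)$ time, and deterministic $\Ot(m)$-time $m^{o(1)}$-approximations for Sparsest Cut, Lowest-Conductance Cut and Minimum Balanced Cut. For simple $n$-vertex graphs with $m\ge n^{1+\delta}$, for any fixed $\delta>0$, we make the loss polylogarithmic, in time $\Ot(m/\eps)$ for the decomposition and $\Ot(m)$ for the cut problems. On such graphs we also obtain a deterministic near-linear-time Laplacian solver and a deterministic linear-time algorithm for edge connectivity. The main tool is a version, for cuts, of the star decomposition that Grossman and Parter \cite{GP17} used to build spanners.
\end{abstract}

\tableofcontents

\section{Introduction \& Related Work}
Expander decomposition reduces a problem on arbitrary graphs to the same problem on well-connected ones. It underlies fast algorithms for Laplacian systems \cite{ST04}, edge connectivity \cite{Sar21}, dynamic connectivity \cite{CGLNPS20,MPY26} and minimum-cost flow \cite{CKLPPS22}. We call the ratio $\eps/\phi$ the \emph{loss} of an $(\eps,\phi)$-decomposition. A loss of $O(\log m)$ is always achievable, and the algorithmic goal is a small loss in as little time as possible. The same techniques approximate Sparsest Cut, Lowest-Conductance Cut and Minimum Balanced Cut, which we call \emph{the three cut problems}. Throughout, \emph{near-linear} means $\Ot(m)=m(\log m)^{O(1)}$ and \emph{almost-linear} means $m^{1+o(1)}$.

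\paragraph{State of the art for randomized algorithms:}
Using the cut-matching game \cite{KRV09}, Saranurak and Wang \cite{SW19} obtained polylogarithmic loss in $\Ot(m/\phi)$ time. Li, Nanongkai, Panigrahi and Saranurak \cite{LNPS23} removed the dependence on $\phi$.

\paragraph{State of the art for deterministic algorithms:}
Chuzhoy, Gao, Li, Nanongkai, Peng and Saranurak \cite{CGLNPS20} achieved loss $m^{o(1)}$ in almost-linear time, and Li and Saranurak \cite{LS21} extended this to weighted graphs. The former paper raises two questions about the three cut problems and the resulting decompositions:
\begin{enumerate}
\item Can a deterministic almost-linear-time algorithm achieve a polylogarithmic approximation?
\item Can a deterministic \emph{near-linear}-time algorithm achieve a subpolynomial approximation?
\end{enumerate}
Chuzhoy \cite{Chu23} answered the first. To our knowledge the second has remained open, and it is the subject of this paper.

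\paragraph{The state of the art on dense graphs:}
A randomized algorithm can sparsify a dense graph by sampling and then afford a slower method on the result. Deterministic substitutes have been costly. Bernstein et al.\ \cite{BBLST25} derandomized the cut-matching game within $\Ot(n^2)$ time, for use in vertex-capacitated flow. Li and Vaughn \cite{LV26} recently computed $(1\pm\eps)$-spectral sparsifiers deterministically in $m^{1+o(1)}+\Ot_\eps(n^2)$ time. For Laplacian systems, the best deterministic bound we know is almost-linear \cite{CGLNPS20}.

\paragraph{A note on near-linear time:}
The known $m^{o(1)}$ overheads exceed every power of $\log m$, and every algorithm that decomposes its whole input inherits them. For instance, the deterministic near-linear-time minimum cut algorithms \cite{KT19,HRW20,HLRW24} had to develop clustering procedures of their own.

\subsection{Our Contribution}
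Our main theorem answers the second question.
\begin{gbox}
\begin{theorem}[General Graphs]\label{thm:general}
Given an $m$-edge graph and $\eps\in(0,1]$, one can deterministically compute an $(\eps,\eps/m^{o(1)})$-expander decomposition in $O(m\log^* m)$ time. For every fixed $\delta>0$, loss $O(m^{\delta})$ is achievable in $O(m)$ time. The three cut problems have deterministic $m^{o(1)}$-approximations running in $\Ot(m)$ time.
\end{theorem}
\end{gbox}
To get a smaller loss we construct a sparsifier that preserves the Laplacian $L_G$ up to a constant factor. It is cruder than that of \cite{LV26}, and it is not a subgraph, but it is much faster to compute.
\begin{gbox}
\begin{lemma}[Constant-Factor Sparsifier]\label{lem:sparsifier}
For every $\delta>0$ there is a constant $\kappa\ge1$ with the following property. Given a simple graph $G$ with $n$ vertices and $m$ edges, one can deterministically compute in $O(m\log n)$ time a graph $X$ on the same vertices, with $O(n^{1+\delta})$ edges and integer weights $O(m)$, such that $L_G/\kappa\preceq L_X\preceq\kappa L_G$.
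\end{lemma}
\end{gbox}
At every polynomial density, this meets the demands of both questions at once.
\begin{gbox}
\begin{theorem}[Dense Graphs]\label{thm:dense}
Fix $\delta>0$. For a simple graph, one can deterministically compute an $(\eps,\eps/(\log n)^{O(1)})$-expander decomposition in $\Ot(m/\eps+n^{1+\delta})$ time, and $(\log n)^{O(1)}$-approximations for the three cut problems in $\Ot(m+n^{1+\delta})$ time.
\end{theorem}
\end{gbox}
Hidden constants, including exponents of logarithms, may depend on $\delta$. We give two applications.
\begin{gbox}
\begin{corollary}\label{cor:apps}
Fix $\delta>0$, and let $G$ be a connected simple graph.
\begin{enumerate}
\item A minimum cut of $G$ can be found deterministically in $O(m+n^{1+\delta})$ time.
\item If $G$ has polynomially bounded positive integer weights, then $L_Gx=y$ can be solved deterministically to relative error $\eps$ in the $L_G$-norm with $O(m\log n+(m+n^{1+\delta})\log(1/\eps))$ operations.
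\end{enumerate}
\end{corollary}
\end{gbox}
For the first problem, the previous deterministic bound is $O(m\log^2n(\log\log n)^2)$ \cite{HRW20}. Linear time on dense graphs was known with randomization \cite{GNT20}.

We do not obtain polylogarithmic loss in near-linear time on \emph{sparse} graphs. That problem remains open, and in particular our results do not derandomize the dynamic algorithms of \cite{MPY26}.

\subsection{Our Approach and Key Ideas in a Nutshell}
We shrink the graph by a factor that pays for the overhead of an almost-linear-time algorithm, and then run that algorithm. Reducing first the vertices and then the edges is a familiar plan \cite{ST04,Mad10}. Vertices are easy to remove by contraction. The difficulty is the edges: the fast deterministic sparsifiers we know of \cite{CGLNPS20,vdB23,LV26} themselves start with an expander decomposition.

\paragraph{A brief description of the construction of Grossman and Parter.}
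The deterministic spanners of \cite{GP17} need no expanders. The vertices are divided into balanced groups. For a group $A$, each outside vertex $x$ keeps a single edge to a \emph{center} $c\in A$. Any other edge $(x,a)$ with $a\in A$ is then spanned once $a$ is connected to $c$. What remains is a problem on the small set $A$, which they call the star graph.

One center edge here stands for arbitrarily many edges. This is harmless for distances, but it destroys cuts. We repair it in two ways.

\subsubsection{Key Idea (I): Stars of Bounded Load}
We let a center edge stand for only $\lambda$ edges, and recurse inside the groups. After $h$ levels about $hm/\lambda$ edges have been kept, and every cut has shrunk by a factor of at most $\lambda^h$. This exponential distortion is affordable, since $\lambda$ only has to match an $m^{o(1)}$ overhead and $h$ may grow very slowly. The result is a subgraph, so its expanders are also expanders in the original graph.

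\subsubsection{Key Idea (II): Giving Every Edge Its Own Center}
For a constant distortion, no edge may be reused more than a constant number of times. We therefore replace each edge $(x,a)$ by two virtual edges $(x,a')$ and $(a',a)$, where $a'$ is chosen separately for that edge. Using two crossing partitions, we arrange that \emph{both} virtual edges lie inside groups. If the partitions are balanced around a typical vertex, the choice of $a'$ can be made by two local injections, so that no edge is overloaded.

\paragraph{Related techniques.}
Fixing labels one digit at a time recalls the algorithm of Blum, Kalai and Wasserman \cite{BKW03}. Hierarchies of virtual edges inside groups appear in the randomized expander routing of Ghaffari, Kuhn and Su \cite{GKS17}, and repeated contraction is used for short cycle decompositions in \cite{LSY19}. Low-congestion spanners were built from expanders and routers in \cite{CKLPPS22,vdB23,CP25}.

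\paragraph{Roadmap.}
Section \ref{sec:general} treats general graphs, which need only the first idea. Section \ref{sec:dense} develops two tools for dense graphs and then proves Theorem \ref{thm:dense}. Appendix \ref{app:cuts} contains standard reductions between cut problems, and Appendix \ref{app:apps} proves Corollary \ref{cor:apps}.

\section{Preliminaries, Notation and Model}
\paragraph{Notation and Definitions.}
The input $G=(V,E)$ is undirected and unweighted, has no loops or isolated vertices, and may have parallel edges unless it is called simple. We write $\vol(S)=\sum_{v\in S}\deg_G(v)$. In a weighted graph $X$, let $e_X(S,T)$ be the weight of the edges between $S$ and $T$, and let $\partial_X(S)=e_X(S,V(X)\setminus S)$. The Laplacian is given by $z^{\top}L_Xz=\sum_{uv}w(uv)(z_u-z_v)^2$. Taking $z$ to be an indicator vector shows that Lemma \ref{lem:sparsifier} preserves all cuts within a factor $\kappa$.

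\paragraph{Expanders and Cut Problems.}
Let $\mu$ assign a positive integer \emph{demand} to each vertex. A set $U$ is a \emph{$(\mu,\psi)$-expander} in $X$ if
\[
e_X(S,U\setminus S)\ \ge\ \psi\min\{\mu(S),\mu(U\setminus S)\}\qquad\text{for all }S\subseteq U.
\]
An \emph{$(\eps,\phi)$-expander decomposition} of $G$ is a partition of $V$ into $(\vol,\phi)$-expanders with at most $\eps m$ edges between parts. Volumes are measured in $G$, so this is stronger than requiring conductance $\phi$ in each induced subgraph. If $\eps<1/m$, the connected components form an $(\eps,\eps)$-decomposition. We therefore assume $\eps\ge1/m$.

In the cut problems the graph is connected. The \emph{sparsity} of a cut $S$ is $\partial(S)/\min\{\mu(S),\mu(V\setminus S)\}$. Sparsest Cut minimizes it for $\mu\equiv1$, and Lowest-Conductance Cut for $\mu=\vol$. Minimum Balanced Cut asks for the smallest cut with volume at least $\vol(V)/3$ on each side. As usual, its approximations are bicriteria: the returned cut has volume at least $\vol(V)/4$ on each side.

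\paragraph{Known Results.}
Call a number \emph{polynomial} if it lies between $m^{-O(1)}$ and $m^{O(1)}$, where $m$ always refers to the original input.
\begin{theorem}[\cite{LS21}, extending \cite{CGLNPS20}]\label{thm:base}
Let $X$ have $s$ vertices and edges in total, with integer weights and demands $\mu$, and let $\psi>0$. Assume that all these numbers are polynomial. In time $O(s\gamma)$ one can deterministically partition $V(X)$ into $(\mu,\psi)$-expanders with total weight at most $\alpha\psi\mu(V(X))$ between parts. One may take either
\begin{enumerate}
\item[(a)] $\alpha=\gamma=m^{o(1)}$, an explicit integer that is at least $2$; or
\item[(b)] $\gamma=O(m^{\eta})$ and $\alpha=(\log m)^{O(1)}$, for any fixed $\eta>0$.
\end{enumerate}
\end{theorem}
A minimum $s$--$t$ cut with polynomial integer capacities can be found deterministically in almost-linear time \cite{vdB23}. After enlarging $\gamma$, this also takes $O(s\gamma)$ time.

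\begin{theorem}[Trimming, {\cite[Theorem 2.1]{SW19}}]\label{thm:trim}
Let $A\subseteq U\subseteq V$, $\phi\in(0,1)$ and $c=e_G(A,U\setminus A)$. Suppose that $c\le\phi\vol(A)/10$, and that $e_G(S,U\setminus S)\ge\phi\vol(S)$ for all $S\subseteq A$ with $\vol(S)\le\vol(A)/2$. In $O(\vol(U)+c\log m/\phi^2)$ time one can deterministically find a $(\vol,\phi/6)$-expander $A'\subseteq A$ with $\vol(A')\ge\vol(A)-4c/\phi$ and $e_G(A',U\setminus A')\le2c$.
\end{theorem}
This is the cited theorem applied to $G[U]$ with loops added to preserve degrees. The next two lemmas are proved in Appendix \ref{app:cuts}.

\begin{lemma}[Cut or Certify]\label{lem:certify}
Let $X,\mu,\psi$ be as in Theorem \ref{thm:base}, with $\psi$ a power of two. Let $U=V(X)$ and $\beta\in(0,1/4]$. In $O(s\gamma)$ time one can find one of the following:
\begin{enumerate}
\item[(i)] a set $S$ with $\mu(S),\mu(U\setminus S)\ge\beta\mu(U)$ and $\partial_X(S)\le4\alpha\psi\mu(U)$;
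\item[(ii)] a possibly empty set $B$ with $\mu(B)\le2\beta\mu(U)$ and $\partial_X(B)\le\psi\mu(B)$, such that $\partial_X(S)\ge\psi\mu(S)/2$ for all $S\subseteq U\setminus B$ with $\mu(S)\le\mu(U)/2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cuts}
Let $X,\mu$ be as in Theorem \ref{thm:base}, with $X$ connected.
\begin{enumerate}
\item A cut whose sparsity is within $O(\alpha)$ of the optimum can be found in $O(s\gamma\log m)$ time.
\item Suppose a procedure partitions $V(X)=V$, for any given polynomial $\psi$, into $(\vol,\psi)$-expanders with weight at most $\Gamma\psi\vol(V)$ between parts. Then $O(\log m)$ calls to it, and $O(s\log m)$ further time, give a $24\Gamma$-approximation for Minimum Balanced Cut in $X$.
\end{enumerate}
\end{lemma}

\paragraph{The Computational Model.}
We use the word RAM with $O(\log m)$-bit words. For Laplacian systems we count arithmetic operations.

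\section{General Graphs in $O(m\log^* m)$ Time}\label{sec:general}
\paragraph{The core construction: stars of bounded load.}
\begin{lemma}\label{lem:stars}
Let $F$ be a multigraph with $N$ vertices and $M$ edges, and let $b,h,\lambda$ be positive integers with $b^h\ge N$. In $O(h(M+N))$ time one can find a subgraph $H\subseteq F$ with at most $h(M/\lambda+Nb)$ edges such that $\partial_F(S)\le\lambda^h\partial_H(S)$ for all $S$.
\end{lemma}
Label the vertices by distinct strings of $h$ digits in base $b$. The groups of level $i$ are the sets of vertices that share their first $i$ digits. The algorithm builds multisets $F_0,\dots,F_h$ of ordered pairs of vertices, where each pair of $F_i$ lies inside a group of level $i$. Every pair remembers an edge of $F$, called its \emph{origin}.

\begin{gbox}
\begin{center}\textbf{Algorithm $\mathsf{BoundedStars}$}\end{center}
Orient the edges of $F$ arbitrarily to get $F_0$. Each pair is its own origin. For $i=0,\dots,h-1$:
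\begin{itemize}
\item \textbf{(SI): Forming packs.} Sort the pairs $(x,a)\in F_i$ into buckets by $x$ and by digit $i+1$ of $a$. Split every bucket into \emph{packs} of $\lambda$ pairs, with at most one smaller pack.
\item \textbf{(SII): Choosing centers.} Pick one pair of each pack as its \emph{leader}. Let $H_i$ be the set of origins of these leaders.
\item \textbf{(SIII): Moving into the groups.} For each non-leader $(x,a)$ whose pack has leader $(x,c)$, put the \emph{successor} $(c,a)$ in $F_{i+1}$, with the same origin.
\end{itemize}
Return $H=H_0\cup\dots\cup H_{h-1}$.
\end{gbox}

\begin{proof}[Proof of Lemma \ref{lem:stars}]
In (SIII), both $c$ and $a$ agree with $x$ on the first $i$ digits, and they agree with each other on digit $i+1$. So the invariant holds, and $F_h$ consists of loops. Each level has at most $M$ pairs and $Nb$ buckets, hence at most $M/\lambda+Nb$ leaders. With radix sort it takes $O(M+N)$ time. The pairs with a given origin form a chain of successors that stops at its first leader, so the sets $H_i$ are disjoint.

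Fix $S$, and say that a pair \emph{crosses} if exactly one of its ends is in $S$. Let $f_i$ and $k_i$ count the crossing pairs and the crossing leaders of $F_i$. Put $s_i=k_0+\dots+k_i$ and $s_{-1}=0$. Among a non-leader $(x,a)$, its leader $(x,c)$ and its successor $(c,a)$, it is impossible that exactly one crosses. We use this in both directions.

First, a crossing pair of $F_i$ either lies in a pack with a crossing leader or has a crossing successor. Thus $f_i\le\lambda k_i+f_{i+1}$. Since $f_h=0$, we get $\partial_F(S)=f_0\le\lambda s_{h-1}$.

Second, consider a crossing leader of level $i$ whose origin does not cross. Its chain changes from non-crossing to crossing at some level $j<i$, and there it is a non-leader in a pack with a crossing leader. Each pack contains non-leaders of at most $\lambda-1$ chains. Therefore $k_i\le\partial_{H_i}(S)+(\lambda-1)s_{i-1}$, that is,
\[
s_i\le\partial_{H_i}(S)+\lambda s_{i-1}.
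\]
It follows that $s_{h-1}\le\lambda^{h-1}\partial_H(S)$, and so $\partial_F(S)\le\lambda^h\partial_H(S)$.
\end{proof}

\paragraph{Making the graph dense.}
Lemma \ref{lem:stars} is useful only if $M$ is much larger than $Nb$. We arrange this by contraction, using a standard tree partition similar to the balanced partitioning lemma of \cite{GP17}.

\begin{lemma}\label{lem:pieces}
Given an integer $\tau\ge1$, in $O(m)$ time one can partition $V$ into connected \emph{pieces} such that:
\begin{enumerate}
\item[(P1)] At most $4m/\tau$ pieces are not entire components. If all degrees are at least $\tau$, all pieces are single vertices.
\item[(P2)] Let $U$ be a union of pieces, $\mu\le\deg_G$ and $\psi\le1$. If $e_G(T,U\setminus T)\ge\psi\min\{\mu(T),\mu(U\setminus T)\}$ for every union of pieces $T\subseteq U$, then $U$ is a $(\mu,\psi/(3\tau))$-expander in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
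Traverse a rooted spanning tree of each component from the leaves up. When the remaining subtree of a vertex $v$ has volume at least $\tau$, detach it as a piece with root $v$. Whatever is left at the top is one more piece. In a component with two or more pieces, at least half of them have volume at least $\tau$. This gives the bound in (P1), and its second claim is immediate. Note also that each \emph{branch} of a piece, meaning the subtree of a child of its root, has volume below $\tau$.

For (P2), take $S\subseteq U$ and put $c=e_G(S,U\setminus S)$. Let $T$ be the union of the pieces whose root is in $S$. A vertex of $S\triangle T$ is separated by $S$ from its root. Hence its branch, together with the edge from that branch to the root, contains one of the $c$ cut edges. Thus $\vol(S\triangle T)\le\tau c$ and $e_G(T,U\setminus T)\le(1+\tau)c$. We conclude that
\[
\min\{\mu(S),\mu(U\setminus S)\}\le\min\{\mu(T),\mu(U\setminus T)\}+\tau c\le\frac{(1+\tau)c}{\psi}+\tau c\le\frac{3\tau c}{\psi}.\qedhere
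\]
\end{proof}

\paragraph{The decomposition algorithm.}
Take $\gamma$ from Theorem \ref{thm:base}(a) and an integer $2\le h\le\log m/\log\gamma$. Such an $h$ exists once $m$ exceeds a constant, and for smaller graphs we output the components.

\begin{gbox}
\begin{center}\textbf{Algorithm $\mathsf{FastDecomposition}$}\end{center}
Set $b=\lceil(2m)^{1/h}\rceil$, $\tau=b\gamma$ and $\psi=\eps/(2\gamma^{h+1})$.
\begin{itemize}
\item \textbf{(SI): Reducing the vertices.} Apply Lemma \ref{lem:pieces}. Output the pieces that are entire components. Contract each other piece and drop loops, obtaining a multigraph $F$.
\item \textbf{(SII): Reducing the edges.} Run $\mathsf{BoundedStars}$ on $F$ with $\lambda=\gamma$, obtaining $H$.
\item \textbf{(SIII): Decomposing.} Apply Theorem \ref{thm:base}(a) to $H$ with parameter $\psi$, using the volume of each piece as its demand. Output the corresponding subsets of $V$.
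\end{itemize}
\end{gbox}

\paragraph{Running Time.}
The graph $F$ has $N\le\min\{2m,4m/\tau\}$ vertices, so $b^h\ge N$. The graph $H$ has at most $h(m/\gamma+Nb)\le5hm/\gamma$ edges. Hence each step takes $O(hm)$ time.

\paragraph{Cut Analysis.}
At most $\gamma\psi\cdot2m$ edges of $H$ join different parts. Summing $\partial_F(U)\le\gamma^h\partial_H(U)$ over the parts $U$ shows that at most $2\gamma^{h+1}\psi m=\eps m$ edges of $G$ do so.

\paragraph{Expansion Analysis.}
Since $H\subseteq F$, each part from (SIII) satisfies the hypothesis of (P2) with $\mu=\vol$. A piece output in (SI) satisfies it trivially. So all parts are $(\vol,\psi/(3\tau))$-expanders, and the loss is
\[
\Gamma=6\tau\gamma^{h+1}=O\big(m^{1/h}\gamma^{h+2}\big).
\]

\begin{proof}[Proof of Theorem \ref{thm:general}]
For a fixed $\delta\in(0,1]$, the choice $h=\lceil2/\delta\rceil$ gives time $O(m)$ and loss $O(m^{\delta})$. For the first claim take
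\[
h=\min\Big\{\log^*m,\ \big\lfloor\sqrt{\log m/\log\gamma}\big\rfloor\Big\}.
\]
Then $h\to\infty$, and $\gamma^{h+2}\le2^{O(\sqrt{\log m\log\gamma})}$. Both factors of $\Gamma$ are therefore $m^{o(1)}$. We keep this $h$ for the cut problems.

For Minimum Balanced Cut, apply Lemma \ref{lem:cuts}(2) to $G$. Its procedure is $\mathsf{FastDecomposition}$ with $\eps=\Gamma\psi$, or the partition into single vertices if $\Gamma\psi>1$.

For the other two problems, let $\OPT$ be the least sparsity in $G$. Let $\OPT'$ be the least sparsity of a union of pieces, with $\OPT'=\infty$ if there is just one piece. On unions of pieces we have $\partial_H\le\partial_G\le\gamma^h\partial_H$. So Lemma \ref{lem:cuts}(1), applied to $H$, finds in $\Ot(m)$ time a cut of sparsity $O(\gamma^{h+1})\OPT'$ in $G$. If all degrees are at least $\tau$, then $\OPT'=\OPT$ by (P1), and we are done. Otherwise a vertex of minimum degree is a cut of sparsity below $\tau$. The better of the two cuts then has sparsity $O(\tau\gamma^{h+1})\min\{1,\OPT'\}$. By (P2), $\min\{1,\OPT'\}\le3\tau\OPT$. The ratio is thus $O(\tau^2\gamma^{h+1})=m^{o(1)}$.
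\end{proof}

\section{Dense Graphs with Polylogarithmic Loss}\label{sec:dense}
\paragraph{The structure of an instance.}
An \emph{instance} of \emph{width} $N$ consists of two vertex sets $L,R$ of size $N$, which may overlap, and a multiset $I$ of pairs in $L\times R$. Its \emph{size} is $M=|I|$. We view $I$ as a multigraph and write $L_I$ for its Laplacian. Our aim is to replace an instance by instances of much smaller width, until few distinct pairs can occur.

\subsection{Key Tool (I): Balanced Colorings}
The following lemma is an application of the folklore greedy rule for balancing vectors.

\begin{lemma}\label{lem:color}
Let $J$ be a multiset of pairs in $L\times R$, where $|L|=|R|=N$, and let $Q$ be the sum of the squared multiplicities of its distinct pairs. Let $t\ge2$ be a power of two dividing $N$. In $O((|J|+N)\log t)$ time one can partition $R$ into $t$ classes of equal size such that
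\[
\sum_{x\in L}\ \sum_{\text{classes }C}\Big|w_x(C)-\frac{w_x(R)}{t}\Big|\le\sqrt{NtQ},
\]
where $w_x(C)$ is the number of pairs $(x,a)\in J$ with $a\in C$. The same holds with $L$ and $R$ exchanged.
\end{lemma}
\begin{proof}
For $a\in R$, let $v_a\in\mathbb{Z}^L$ list the multiplicities of the pairs $(x,a)$. Then $Q=\sum_a\|v_a\|^2$. Starting from the single class $R$, we bisect all classes $\log t$ times.

To bisect $C$, group its vertices arbitrarily into couples $\{a,a'\}$, and keep a running sum $s$, initially $0$. For each couple, name its members so that $\langle s,v_a-v_{a'}\rangle\le0$. Put $a$ in $C_0$ and $a'$ in $C_1$, and add $v_a-v_{a'}$ to $s$. All entries of $v_a$ and $v_{a'}$ are nonnegative, so $\|s\|^2$ grows by at most $\|v_a\|^2+\|v_{a'}\|^2$. At the end,
\[
\sum_x\big(w_x(C_0)-w_x(C_1)\big)^2=\|s\|^2\le\sum_{a\in C}\|v_a\|^2 .
\]
The time is linear in $|C|$ and in the number of pairs ending in $C$, if we reset only the entries of $s$ that were touched.

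Let $D_i=\sum_x\sum_C(w_x(C)-w_x(R)/2^i)^2$ after $i$ rounds, so that $D_0=0$. The identity $y^2+z^2=\frac12(y+z)^2+\frac12(y-z)^2$ gives $D_{i+1}\le D_i/2+Q/2$. Hence $D_i\le Q$ for all $i$. The claim follows from Cauchy--Schwarz over the $Nt$ terms.
\end{proof}

\subsection{Key Tool (II): Rerouting Edges into Groups}
\begin{lemma}[Rerouting Lemma]\label{lem:reroute}
Let $b\ge2$ be a power of two. Let $I$ be an instance of size $M\ge N$ whose width $N\ge b^2$ is a power of $b$. In $O(M\log M)$ time one can compute:
\begin{enumerate}
\item[(R1)] a multiset with at most $4Nb^4$ distinct pairs;
\item[(R2)] one instance of width $N$ and size at most $M/b$;
\item[(R3)] $2b$ instances of width $N/b$, each of size at most $M$.
\end{enumerate}
Their union $I'$ satisfies $|I'|\le2M$ and $\frac12L_I\preceq L_{I'}\preceq13L_I$.
\end{lemma}

Call a pair \emph{heavy} if its multiplicity exceeds $M/(4Nb^4)$. Arithmetic on colors is modulo $b$.

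\begin{gbox}
\begin{center}\textbf{Algorithm $\mathsf{Reroute}$}\end{center}
\begin{itemize}
\item \textbf{(S0): Handling heavy pairs.} All copies of heavy pairs form (R1). Let $J$ be the rest.
\item \textbf{(SI): Defining the groups.} Apply Lemma \ref{lem:color} to $J$ twice. Give each $x\in L$ a color $\chi(x)\in\mathbb{Z}_b$, and each $a\in R$ a color $(p(a),q(a))\in\mathbb{Z}_b^2$.
\item \textbf{(SII): Matching at $R$.} For every $a\in R$ and $j\in\mathbb{Z}_b$, map as many as possible of the pairs $(x,a)\in J$ with $\chi(x)=j$ injectively to pairs $(x',a)\in J$ with $\chi(x')=j+p(a)$. Call the resulting partial map $\pi$.
\item \textbf{(SIII): Matching at $L$.} For every $x'\in L$ and $(i,j)\in\mathbb{Z}_b^2$, map as many as possible of the pairs $(x',a)\in J$ where $a$ has color $(i,j)$ injectively to pairs $(x',a')\in J$ where $a'$ has color $(\chi(x')-i,\,j)$. Call the resulting partial map $\rho$.
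\item \textbf{(SIV): Rerouting.} For each $e=(x,a)\in J$, if $\rho(\pi(e))=(x',a')$ is defined, replace $e$ by $(x,a')$ and $(a',a)$. These pairs form (R3). The other pairs of $J$ form (R2).
\end{itemize}
\end{gbox}

\begin{proof}[Proof of Lemma \ref{lem:reroute}]
There are at most $4Nb^4$ distinct heavy pairs, which gives (R1). Sorting and Lemma \ref{lem:color} give the time bound, and $|I'|\le2M$ is clear. At each vertex, the rule in (SII) or (SIII) permutes the colors. So $\pi$ and $\rho$ are injective on their domains.

\emph{The new pairs lie in groups.} In (SIV) we have $\chi(x')=\chi(x)+p(a)$, and hence
\[
p(a')=\chi(x')-p(a)=\chi(x),\qquad q(a')=q(a).
\]
So $(x,a')$ lies in one of the $b$ instances $\chi^{-1}(j)\times p^{-1}(j)$, and $(a',a)$ lies in one of the $b$ instances $q^{-1}(j)\times q^{-1}(j)$. Each of these has width $N/b$ and receives at most one pair per pair of $J$. This gives (R3).

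\emph{Few pairs are left over.} Consider a vertex whose numbers of pairs by color are $w_c$, with average $\bar w$, and let $\sigma$ be the permutation of colors used there. The number of its pairs with no image is
\[
\sum_c\max\{0,\,w_c-w_{\sigma(c)}\}=\tfrac12\sum_c|w_c-w_{\sigma(c)}|\le\sum_c|w_c-\bar w|.
\]
Since $J$ has no heavy pair, $Q\le M^2/(4Nb^4)$. By Lemma \ref{lem:color}, each of $\pi$ and $\rho$ is undefined on at most $\sqrt{Nb^2Q}\le M/(2b)$ pairs. As $\pi$ is injective, $\rho\circ\pi$ is undefined on at most $M/b$ pairs. This gives (R2).

\emph{The Laplacian is preserved.} Fix a vector $z$ and write $\Delta(u,v)=(z_u-z_v)^2$. For a rerouted pair, $\Delta(x,a)\le2\Delta(x,a')+2\Delta(a',a)$. Hence $L_I\preceq2L_{I'}$. Conversely, the walk $x,a,x',a'$ consists of $e$, $\pi(e)$ and $\rho(\pi(e))$, and its last two steps join $a$ to $a'$. By Cauchy--Schwarz,
\[
\Delta(x,a')+\Delta(a',a)\le3\Delta(e)+5\Delta(\pi(e))+5\Delta(\rho(\pi(e))).
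\]
Each pair of $I$ plays each of these three roles at most once. A pair that is kept in (R1) or (R2) contributes its own $\Delta$ in place of the first role. So its total coefficient is at most $13$ in every case, and $L_{I'}\preceq13L_I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sparsifier}]
Let $b$ be the least power of two exceeding $n^{\delta/5}$, and let $N_0\le bn$ be the least power of $b$ that is at least $n$. Orient the edges of $G$ and add dummy vertices to get an instance of width $N_0$. Call an instance \emph{final} if $N\le b$ or $M\le4Nb^4$. A final instance has at most $4Nb^4$ distinct pairs, and we add it to $X$. For any other instance we run $\mathsf{Reroute}$, add (R1) to $X$, and recurse on (R2) and (R3). At the end we drop loops and merge parallel edges into weights. If the first instance is final we simply return $G$.

The product $NM$ starts at no more than $bn^3$ and falls by a factor of at least $b$ in each recursive call. So the depth is at most a constant $D=O(1+1/\delta)$. At depth $j$, the widths sum to at most $3^jN_0$ and the sizes sum to at most $2^jm$. Hence $X$ has $O(N_0b^4)=O(n^{1+\delta})$ edges, its weights are $O(m)$, and the total time is $O(m\log n)$. Induction on the depth gives $2^{-D}L_G\preceq L_X\preceq13^DL_G$, so $\kappa=13^D$ suffices.
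\end{proof}

\subsection{Expander Decomposition in $\Ot(m/\eps+n^{1+\delta})$ Time}
The sparsifier $X$ is not a subgraph, so an expander in $X$ need not induce an expander in $G$. We therefore use $X$ only to find a cut or a certificate, and follow the recursion of Saranurak and Wang \cite{SW19}.

Use Lemma \ref{lem:sparsifier} with $\delta/2$, and Theorem \ref{thm:base}(b) with $\eta=\delta/4$. Let $\beta=1/(100\kappa^2)$. Let $\psi$ be the largest power of two below $\eps/(C\alpha\log m)$, for a sufficiently large constant $C$, and let $\phi=\psi/(2\kappa)$. We call the following procedure on $U=V$.

\begin{gbox}
\begin{center}\textbf{Algorithm $\mathsf{DenseDecomposition}(U)$}\end{center}
If $U$ is empty, stop. If $U$ is a single vertex, output it and stop.
\begin{itemize}
\item \textbf{(SI): Sparsifying.} Compute the sparsifier $X$ of $G[U]$. Apply Lemma \ref{lem:certify} to $X$ with demands $\mu=\vol$ and parameters $\psi,\beta$.
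\item \textbf{(SII): Handling a balanced cut.} In case (i), recurse on $S$ and on $U\setminus S$.
\item \textbf{(SIII): Handling a certificate.} In case (ii), apply Theorem \ref{thm:trim} to $A=U\setminus B$ with parameter $\phi$. Output $A'$ and recurse on $U\setminus A'$.
\end{itemize}
\end{gbox}

\subsection{Analysis of $\mathsf{DenseDecomposition}$}
\paragraph{Expansion Analysis.}
We check the hypotheses of Theorem \ref{thm:trim} in (SIII). Every $S\subseteq A$ with $\vol(S)\le\vol(A)/2$ satisfies $e_G(S,U\setminus S)\ge\partial_X(S)/\kappa\ge\phi\vol(S)$. Moreover $\vol(A)\ge(1-2\beta)\vol(U)\ge0.98\vol(U)$, and
\[
c=e_G(A,B)\le\kappa\psi\vol(B)\le4\kappa^2\beta\phi\vol(U)=\frac{\phi\vol(U)}{25}\le\frac{\phi\vol(A)}{10}.
\]
So $A'$ is a $(\vol,\phi/6)$-expander, with $\vol(A')\ge(0.98-0.16)\vol(U)$. The loss is $6\eps/\phi=(\log n)^{O(1)}$.

\paragraph{Cut Analysis.}
In both cases a recursive call receives at most a $1-\beta$ fraction of the volume. The depth is therefore $O(\log m)$, and the sets at any one depth are disjoint. A call cuts at most $4\kappa\alpha\psi\vol(U)$ edges in (SII), and at most $2c\le\psi\vol(U)$ edges in (SIII). In total $O(\alpha\psi m\log m)$ edges are cut, which is at most $\eps m$ when $C$ is large enough.

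\paragraph{Running Time.}
A call spends $O(\vol(U)\log n)$ time on the sparsifier and $O(\vol(U)\log m/\phi)$ time on trimming. Since $m\le n^2$, Lemma \ref{lem:certify} takes $O(|U|^{1+\delta/2}n^{\delta/2})$ time. Summing over the $O(\log m)$ depths gives $\Ot(m/\eps+n^{1+\delta})$.

\paragraph{The three cut problems.}
Compute one sparsifier $X$ of $G$ and apply Lemma \ref{lem:cuts} to it, with Theorem \ref{thm:base}(b) as the procedure in part (2). All cuts are preserved within a factor $\kappa$. So the ratios are $O(\kappa^2\alpha)=(\log n)^{O(1)}$, and the time is $\Ot(m+n^{1+\delta})$. This completes the proof of Theorem \ref{thm:dense}.

\appendix
\section{Missing Details for the Cut Problems}\label{app:cuts}
We use one simple fact twice. If $\beta\le1/4$ and no part of a partition has more than a $1-\beta$ fraction of the demand, then some union of parts has a fraction between $\beta$ and $1-\beta$. Indeed, take a part with fraction at least $\beta$ if there is one, and otherwise add parts until $\beta$ is reached.

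\begin{proof}[Proof of Lemma \ref{lem:certify}]
Apply Theorem \ref{thm:base} with parameter $4\psi$. If no part has demand above $(1-\beta)\mu(U)$, a union of parts gives (i). Otherwise let $A$ be the large part, and let $Z=U\setminus A$. In the manner of Andersen and Lang \cite{AL08}, let $B$ minimize
\[
g(S)=\partial_X(S)+\psi\mu(S\cap A)-\psi\mu(S\cap Z).
\]
This is a minimum cut computation, in which each $v\in Z$ is joined to the source and each $v\in A$ to the sink with capacity $\psi\mu(v)$. From $g(B)\le g(\emptyset)=0$ we get $\partial_X(B)\le\psi\mu(B)$ and $\mu(B\cap A)\le\mu(B\cap Z)$. The latter gives $\mu(B)\le2\mu(Z)\le2\beta\mu(U)$.

Now let $S\subseteq U\setminus B$ have $\mu(S)\le\mu(U)/2$. Since $g(B\cup S)\ge g(B)$ and $\partial_X(B\cup S)\le\partial_X(B)+\partial_X(S)$,
\[
\partial_X(S)\ge\psi\mu(S\cap Z)-\psi\mu(S\cap A).
\]
Also $\mu(A\setminus S)\ge\mu(U)/4\ge\mu(S\cap A)/2$. As $A$ is a $(\mu,4\psi)$-expander, $\partial_X(S)\ge2\psi\mu(S\cap A)$. Adding the two bounds gives $2\partial_X(S)\ge\psi\mu(S)$, which proves (ii).
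\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cuts}]
In both parts the optimum $\OPT$ is polynomial. We try all powers of two $\psi$ in a polynomial range and return the best cut found.

For (1), use Lemma \ref{lem:certify} with $\beta=1/4$, and consider $\psi\in(2\OPT,4\OPT]$. Case (ii) with $B=\emptyset$ would imply $\OPT\ge\psi/2$, so it does not occur. Either other outcome is a cut of sparsity at most $16\alpha\psi\le64\alpha\OPT$.

For (2), consider $\psi$ with $12\OPT<\psi\vol(V)\le24\OPT$. Suppose a part had volume above $\frac34\vol(V)$. The optimal cut would leave volume at least $\vol(V)/12$ of that part on each side, giving the contradiction $\OPT\ge\psi\vol(V)/12$. Hence some union of parts has between $1/4$ and $3/4$ of the volume, and its cut has weight at most $\Gamma\psi\vol(V)\le24\Gamma\OPT$.
\end{proof}

\section{Missing Details for Corollary \ref{cor:apps}}\label{app:apps}
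\paragraph{Edge connectivity.}
We use the contraction argument of \cite{KT19,Sar21} and two known deterministic algorithms. The first finds a minimum cut of a weighted graph in near-linear time \cite{HLRW24}. The second finds, in $O(m)$ time, a subgraph with at most $kn$ edges that keeps at least $\min\{k,\partial_G(S)\}$ edges of every cut $S$ \cite{NI92}.

Let $d$ be the minimum degree. If $d\le n^{\delta/2}$, the subgraph for $k=d+1$ has the same minimum cuts as $G$, and we find one in $\Ot(n^{1+\delta/2})$ time.

Otherwise, Theorem \ref{thm:general} gives loss $O(n^{\delta/4})$ in $O(m)$ time. We may assume that $n$ is large, so we can take $\phi=10/d$ and $\eps=O(n^{-\delta/4})$. The \emph{core} of a part $U$ is the set of $v\in U$ with at least $\frac35\deg(v)$ neighbors in $U$.

We claim that a minimum cut with fewer than $d$ edges splits no core. Both sides of such a cut have at least two vertices. Within $U$, the side of smaller volume has volume below $d/\phi=d^2/10$, and hence has fewer than $d/10$ vertices. Since $G$ is simple, a core vertex $v$ on that side would have more than $\frac35\deg(v)-d/10\ge\deg(v)/2$ neighbors across the cut. Moving $v$ would give a smaller cut, which proves the claim.

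Now contract every core. A vertex outside the cores sends more than $2/5$ of its edges to other parts, so these vertices have total volume at most $5\eps m$. Hence at most $6\eps m=O(mn^{-\delta/4})$ edges survive. If the contracted graph has more than one vertex, we find its minimum cut in $O(m)$ time. We return the best of this cut and a vertex of degree $d$.

\paragraph{Laplacian systems.}
Round the weights down to powers of two. Apply Lemma \ref{lem:sparsifier}, with $\delta/2$, to each of the $O(\log n)$ weight classes, and add the results with the corresponding weights. In $O(m\log n)$ time this gives a graph $X$ with $\Ot(n^{1+\delta/2})$ edges and $L_X/K\preceq L_G\preceq KL_X$, where $K=2\kappa$.

Write $\|z\|_G^2=z^{\top}L_Gz$, and similarly for $X$. Given $r$ orthogonal to the all-ones vector, the deterministic solver of \cite{CGLNPS20} returns $u$ with $\|u-L_X^+r\|_X\le\theta\|L_X^+r\|_X$. For constant $\theta$ its time is almost-linear in the size of $X$, and hence $O(n^{1+\delta})$. We take $\theta=1/(2K^2)$.

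Starting from $x=0$, repeatedly compute $u$ for $r=y-L_Gx$ and set $x\leftarrow x+u/K$. Let $f=L_G^+y-x$ be the current error, so that $r=L_Gf$. The new error is
\[
\Big(f-\tfrac1KL_X^+L_Gf\Big)-\tfrac1K\big(u-L_X^+r\big).
\]
Modulo constant vectors, $L_X^+L_G$ is self-adjoint for $\|\cdot\|_G$ and has eigenvalues in $[1/K,K]$. So the first term has norm at most $(1-K^{-2})\|f\|_G$. The second has norm at most $\theta K^{-1/2}\|L_X^+L_Gf\|_X\le\theta\|f\|_G$. Each iteration thus multiplies the error by at most $1-1/(2K^2)$ and costs $O(m+n^{1+\delta})$ operations. After $O(\log(1/\eps))$ iterations, $\|x-L_G^+y\|_G\le\eps\|L_G^+y\|_G$.

\end{document}
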